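\documentclass{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\bR}{\mathbf R}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Equilateral triangles above dimension $d/2+1+o(1)$]{Equilateral triangles in subsets of $\R^d$ of Hausdorff dimension $\frac d2+1+o(1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for large $d$, every Borel subset of $\R^d$ of Hausdorff dimension greater than $\frac d2+1+d^{-c}$ contains the vertices of an equilateral triangle, where $c>0$ is an absolute constant. The thresholds known before were non-explicit and close to $d$. By an example of M\'ath\'e, dimension $\frac d2$ does not suffice, so our threshold is optimal up to an additive $1+o(1)$. For regular simplices with $n$ vertices we obtain the threshold $\frac d2+O_n(1)$.
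\end{abstract}

\maketitle

\section{Introduction}

Which notions of size force a subset of $\R^d$ to contain a similar copy of a prescribed finite set? Bourgain (\cite{B86}) showed that a set of positive upper density contains copies of every non-degenerate simplex with at most $d$ vertices, at all large scales. For Lebesgue null sets one measures size by Hausdorff dimension, and the equilateral triangle is the basic test case. Let $s(d)$ be the least $s\in[0,d]$ such that every Borel set $E\subset\R^d$ with $\dim_H E>s$ contains the vertices of an equilateral triangle. Examples of Falconer (\cite{F92}) and Maga (\cite{Ma10}) show that $s(2)=2$.

The first positive result for general sets is due to Iosevich and Liu (\cite{IL19}). For $d\ge4$ they found an equilateral triangle in every compact set carrying a probability measure with $\mu(B(x,r))\le c_\mu r^s$, provided that $s$ exceeds some $s_0(d,c_\mu)<d$. The next theorem removes the dependence on $c_\mu$ and gives $s(d)<d$ for all $d\ge3$.

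\begin{theorem}[Iosevich and Magyar, \cite{IM23}]\label{IM}
Let $V\subset\R^d$ be a non-degenerate simplex with $d$ vertices. There is $s_0<d$ such that every compact subset of $\R^d$ of dimension at least $s_0$ contains a similar copy of $V$.
\end{theorem}

Its authors remark that their $s_0$ is very close to $d$ and not explicit, and that explicit exponents would need a different approach to the lower bound on the number of configurations. The known obstruction lies far below.

\begin{theorem}[M\'ath\'e, \cite{M17}]\label{Mathe}
There is a compact subset of $\R^d$ of dimension $\frac d2$ which contains no equilateral triangle.
\end{theorem}

Much more is known when no particular shape is prescribed. Palsson and Romero Acosta (\cite{PR}) give explicit thresholds above which the congruence classes of triangles have non-empty interior, and OpenAI (\cite{OAI}) has recently released a proof of the Falconer distance conjecture, with threshold $\frac d2$. Results of this kind do not say which configurations occur.

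Over finite fields, on the other hand, prescribed triangles are well understood. Hart and Iosevich (\cite{HI08}) found them in subsets of $\mathbb F_q^d$ of size $Cq^{\frac{2d}3+1}$, and Parshall (\cite{P17}) lowered this to $Cq^{\frac d2+1}$. We reach the latter exponent, asymptotically, in Euclidean space.

\subsection{Statement of results}

\begin{theorem}\label{main}
There is an absolute constant $c>0$ with the following property. Let $n\ge3$ and $d\ge d_0(n)$. If $E\subset\R^d$ is a Borel set with
$$\dim_H E>\frac d2+\binom n2-2+d^{-c},$$
then $E$ contains $n$ distinct points whose mutual distances are all equal.
\end{theorem}

Taking $n=3$ and using Theorem \ref{Mathe}, we get, for all large $d$,
$$\frac d2\le s(d)\le\frac d2+1+d^{-c}.$$
We do not determine where in this interval $s(d)$ lies. Nor do we compute $d_0(n)$, so in low dimensions we add nothing to Theorem \ref{IM}.

\subsection{Structure of the proof}
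As in \cite{IL19}, we count configurations by a Fourier integral and show that the count is positive. Here positivity comes from letting $d\to\infty$, rather than from letting $\dim_HE\to d$. There are three steps.
\begin{itemize}
\item STEP 1: Choose a location, a scale and a measure on $E$, and express the count as a Fourier integral.
\item STEP 2: Show that, uniformly in $d$, only bounded frequencies matter.
\item STEP 3: Show, by real analyticity in the limit $d\to\infty$, that the bounded frequencies contribute a positive amount.
\end{itemize}

The main difficulty is in STEP 2. The kernel $e^{iax\cdot y}$ does not oscillate at all when $x$ and $y$ range over orthogonal subspaces of dimension $\frac d2$. Lemma \ref{bilinear} says that, in high dimensions, this is essentially the only obstruction.

Several ideas come from elsewhere. The normalization in STEP 1 is a Gaussian version of the passage to a densest ball in \cite{IM23}, credited there to Petridis. Estimating the Fourier integral through the bilinear form on one edge is also done in \cite{LMP}, in $\mathbb Z^d$. Passing to sums of many points to gain at the exponent $\frac d2$ follows Bourgain's two-source extractor (\cite{B05}). STEP 3 uses the weak regularity argument of Frieze and Kannan (\cite{FK99}), and Section \ref{sechigh} uses the classical fact that the Mehler kernel commutes with the Fourier transform.

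\vskip.125in

{\bf Notation.} We fix $n$ and take $d$ large in terms of $n$. Constants written $C$, or implied by $\lesssim$ and $O(\cdot)$, never depend on $d$. They may depend on $n$ in Section \ref{secmain} and are absolute afterwards. The symbol $o(1)$ refers to $d\to\infty$. We put $\widehat\omega(\xi)=\int e^{i\xi\cdot x}d\omega(x)$, and $G$ is a standard Gaussian vector. For a symmetric matrix $B$ we write $B[x]=Bx\cdot x$, and $\|B\|$, $\|B\|_2$ are its operator and Hilbert--Schmidt norms. For a positive measure $\mu$, a matrix $B\succ0$ and $t>0$, let
$$Q_\mu(B)=\sup_{v\in\R^d}\int e^{-B[x-v]/2}\,d\mu(x),\qquad Q_\mu(t)=Q_\mu(tI).$$
A Gaussian density is an average of translates of any narrower one. Hence
\begin{equation}\label{Qmon}
(\det B)^{1/2}Q_\mu(B)\le t^{d/2}Q_\mu(t)\qquad\text{if }0\prec B\preceq tI.
\end{equation}

\section{Proof of Theorem \ref{main}}\label{secmain}

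Let $c$ be the constant of Lemma \ref{bilinear} below, and put
$$p=\binom n2-1,\qquad \sigma=p-1+d^{-c},\qquad s=\frac d2+\sigma,\qquad \Omega=\{x:|x|^2\le s+1\}.$$
Thus $\dim_HE>s$, and $|x|^2\le d$ on $\Omega$.

\subsection{Proof of STEP 1}
By Frostman's lemma, a compact subset of $E$ carries a non-zero measure $\mu$ with $\mu(B(x,r))\le r^{t}$ for some $t>s$. The continuous function
$$(\tau,v)\mapsto\tau^{s/2}\int e^{-\tau|x-v|^2/2}d\mu(x)$$
tends to zero outside compact subsets of $(0,\infty)\times\R^d$, so it has a maximum. After applying a similarity and multiplying $\mu$ by a constant, the maximum equals $1$ and is attained at $(1,0)$. Then $d\nu_0=e^{-|x|^2/2}d\mu$ is a probability measure, and
\begin{equation}\label{norm}
Q_\mu(\tau)\le\tau^{-s/2}\quad(\tau>0),\qquad \int e^{v\cdot x}d\nu_0\le e^{|v|^2/2},\qquad \int|x|^2d\nu_0=s.
\end{equation}
The second statement is the case $\tau=1$ of the first, and the third follows by differentiating in $\tau$ at the maximum. By Markov's inequality $\nu_0(\Omega)\ge1/(s+1)$. So there is a shell
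$$F_0=\{x\in\operatorname{supp}\mu:\ s_0\le|x|^2\le s_0+1\}\subset\Omega,\qquad \nu_0(F_0)\ge d^{-2}.$$

Let $\mathcal S$ be the set of symmetric matrices with $0\preceq\Sigma\preceq1.01I$ and $\tr\Sigma\ge0.49d$. For $\Sigma\in\mathcal S$ put $Z_\Sigma=\{x\in F_0:\Sigma[x]\le d/20\}$. We define a set $F$ and numbers $L,\alpha$ as follows.

\vskip.06in
Case 1: $\nu_0(Z_\Sigma)\le e^{-d^{2c}}$ for all $\Sigma\in\mathcal S$. Put $F=F_0$, $L=d^2$ and $\alpha=d^2e^{-d^{2c}}$.

\vskip.06in
Case 2: $\nu_0(Z_{\Sigma_0})>e^{-d^{2c}}$ for some $\Sigma_0\in\mathcal S$. Put $F=Z_{\Sigma_0}$, $L=e^{d^{2c}}$ and $\alpha=e^{-d^{1/300}}$.
\vskip.06in

Let $\nu$ be the normalized restriction of $\nu_0$ to $F$. In both cases $\nu\le L\nu_0$.

To rule out trivial configurations we separate the vertices. By \eqref{norm} with $\tau=4$, a cube of side $\frac12$ has $\nu$-measure at most $Le^{d/8}2^{-s}=o(1)$. For a random translate of the grid of such cubes, the $d^{-2}$-neighborhood of the grid hyperplanes has expected $\nu$-measure $O(1/d)$. Removing this neighborhood and grouping the cubes, we get compact sets $F_1,\dots,F_n\subset F$, at mutual distances at least $d^{-2}$, with $\nu(F_i)\ge\frac1{2n}$. Let $x_1,\dots,x_n$ be independent, with $x_i$ distributed according to the normalized restriction of $\nu$ to $F_i$. Put
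$$D_{ij}=\frac{|x_i-x_j|^2-2s_0}{2\sqrt d}=-\frac{x_i\cdot x_j}{\sqrt d}+O(d^{-1/2}),\qquad i<j.$$
We claim that
\begin{equation}\label{tight}
\sum_{i<j}\E D_{ij}^2\le C_1=C_1(n).
\end{equation}
Let $\Gamma=\int xx^T d\nu$ and $H=\Gamma/(2\|\Gamma\|_2)$. Taking $v=H^{1/2}G$ in \eqref{norm} and averaging gives
$$\int e^{H[x]/2}d\nu_0\le\det(I-H)^{-1/2}\le e^{\tr H}\le e^{\sqrt d/2}.$$
By Jensen's inequality, $\|\Gamma\|_2/4\le\log L+\sqrt d/2$. Since $\iint(x\cdot y)^2d\nu\, d\nu=\|\Gamma\|_2^2$, this proves \eqref{tight}.

Let $\mathcal H$ be the $p$-dimensional space of vectors $\bR=(R_{ij})_{i<j}$ with $\sum R_{ij}=0$. Fix a smooth $\chi:\mathcal H\to[0,1]$, equal to $1$ for $|\bR|\le1$ and to $0$ for $|\bR|\ge2$. Define
$$\Phi(\bR)=\E\exp\Big(i\sum_{j<k}R_{jk}D_{jk}\Big),\qquad J(T)=\int_{\mathcal H}\chi(\bR/T)\Phi(\bR)\,d\bR .$$
Then $J(T)=\E\,T^p\widehat\chi(TD^*)$, where $D^*$ is the orthogonal projection of $(D_{ij})$ to $\mathcal H$. If $E$ does not contain $n$ distinct equidistant points, then $D^*$ does not vanish on the compact set $F_1\times\dots\times F_n$, and therefore
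\begin{equation}\label{Jzero}
\lim_{T\to\infty}J(T)=0.
\end{equation}
We shall show that \eqref{Jzero} is false when $d$ is large.

\subsection{Proof of STEP 2}
The three lemmas in this subsection are proved in later sections. Condition \eqref{HW} below is an inequality of Hanson--Wright type (see \cite{RV13}).

\begin{definition}\label{defreg}
A mean zero random vector $u$ is \emph{$\kappa$-concentrated} if
\begin{equation}\label{HW}
\log\E e^{v\cdot u+H[u]}\le\E H[u]+\kappa\big(|v|^2+\|H\|_2^2\big)
\end{equation}
for all vectors $v$ and all symmetric $H$ with $\|H\|\le1/\kappa$.

Let $N>1$ and $\ell=\log N$. A probability measure $\lambda$ on $\{|x|^2\le d\}$, with mean $\bar x$ and covariance matrix $\Sigma$, is \emph{$N$-regular} if
\begin{itemize}
\item[(a)] $|\bar x|^2\le d/1000$ and $\Sigma\in\mathcal S$;
\item[(b)] $Q_{\lambda^{*m}}(t)\le(1+mt/2)^{-\frac d4+\frac d{2\ell}}$ for all integers $m\ge1$ and all $t>0$;
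\item[(c)] with $S=\Sigma+I/N$ and $x\sim\lambda$, the vector $S^{-1/2}(x-\bar x)$ is $4\ell^3$-concentrated.
\end{itemize}
\end{definition}

\begin{lemma}\label{pieces}
There is an absolute constant $N_0$ such that, for $N_0\le N\le\exp(d^{1/4})$, every Borel set $X\subset\Omega$ with $\nu_0(X)\ge e^{-\sqrt d}$ carries an $N$-regular measure.
\end{lemma}

For complex measures $\omega,\omega'$ write
$$\mathcal B_R(\omega,\omega')=\iint e^{iR\,x\cdot y/\sqrt d}\,d\omega(x)\,d\omega'(y).$$

\begin{lemma}\label{bilinear}
There are absolute constants $R_0\ge1$ and $0<c<10^{-4}$ such that for each $R\in[R_0,\exp(d^{4c})]$ there is $N\in[N_0,\exp(d^{1/4})]$ with the following property. If $\lambda_1,\lambda_2$ are $N$-regular and their covariance matrices satisfy $\tr(\Sigma_1\Sigma_2)\ge d/25$, then for all $|f|,|g|\le1$,
$$|\mathcal B_R(f\lambda_1,g\lambda_2)|\le\eta:=\max\big(e^{-R},e^{-d^{1/300}}\big).$$
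\end{lemma}

We deduce that for Borel sets $X,Y\subset F$ and functions $|f|\le\one_X$, $|g|\le\one_Y$,
\begin{equation}\label{hered}
|\mathcal B_R(f\nu,g\nu)|\le e^{R_0-|R|}\nu(X)\nu(Y)+4\alpha,\qquad|R|\le\exp(d^{4c}).
\end{equation}
By conjugation and the trivial bound we may assume $R\ge R_0$. Since $\eta\le e^{-R}+\alpha$, failure of \eqref{hered} implies $|\mathcal B_R(f\nu,g\nu)|>\eta\nu(X)\nu(Y)+3\alpha$. Then
$$X'=\{x\in X:\ |\mathcal B_R(\delta_x,g\nu)|>\eta\nu(Y)+2\alpha\}$$
has $\nu(X')\ge\alpha$, so that $\nu_0(X')\ge\alpha/L\ge e^{-\sqrt d}$. By Lemma \ref{pieces}, $X'$ carries an $N$-regular measure $\lambda_1$. For a suitable unimodular $f_1$ we have $\mathcal B_R(f_1\lambda_1,g\nu)>\eta\nu(Y)+2\alpha$. Hence
$$Y'=\{y\in Y:\ |\mathcal B_R(f_1\lambda_1,\delta_y)|>\eta\}$$
has $\nu(Y')\ge2\alpha$. To contradict Lemma \ref{bilinear}, it suffices to find an $N$-regular $\lambda_2$ on $Y'$ with $\tr(\Sigma_1\Sigma_2)\ge d/25$.

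In Case 1 we have $\nu(Z_{\Sigma_1})\le\alpha$, so we can take $\lambda_2$ on $Y'\setminus Z_{\Sigma_1}$. Then $\tr(\Sigma_1\Sigma_2)\ge d/20-\Sigma_1[\bar x_2]\ge d/25$. In Case 2 take any $N$-regular $\lambda_2$ on $Y'$. Then $\tr(\Sigma_0\Sigma_i)\le d/20$ for $i=1,2$. With $t=\tr(\Sigma_0+\Sigma_1+\Sigma_2)\ge1.47d$, we get
$$t^2/d\le\tr\big((\Sigma_0+\Sigma_1+\Sigma_2)^2\big)\le1.01t+d/5+2\tr(\Sigma_1\Sigma_2),$$
so $\tr(\Sigma_1\Sigma_2)\ge d/5$. This proves \eqref{hered}.

Given $\bR$, choose $i<j$ with $|R_{ij}|\ge|\bR|/n$ and freeze the other vertices. Every term of the phase except $-R_{ij}x_i\cdot x_j/\sqrt d$ depends on at most one of $x_i,x_j$. Thus \eqref{hered} gives
\begin{equation}\label{middle}
|\Phi(\bR)|\lesssim e^{-|\bR|/n}+\alpha,\qquad|\bR|\le\exp(d^{4c}).
\end{equation}

For higher frequencies we use the next estimate. It is essential that its constant is polynomial in $d$.

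\begin{lemma}\label{high}
Let $|a|\ge d^3$ and $h=|a|/d^2$. Let $\phi\in C^\infty(\R^2)$ be supported in $|q|\le h$, with $|\partial^\gamma\phi|\le h^{-|\gamma|}$ for $|\gamma|\le5$. Let $z\in\Omega$ and
$$\Delta(x,y)=\tfrac12\big(|x-y|^2-|x-z|^2,\ |y-z|^2-|x-z|^2\big).$$
If $|f|,|g|\le1$ vanish outside $\{x\in\Omega:|x-z|\ge d^{-2}\}$, then
$$\Big|\int\phi(q)\iint e^{-iax\cdot y+iq\cdot\Delta(x,y)}f(x)g(y)\,d\nu_0(x)\,d\nu_0(y)\,dq\Big|\lesssim d^4|a|^{1-\sigma}.$$
\end{lemma}

Let $T\ge d^4$ and $A=T/\sqrt d$. In $J(2T)-J(T)$ substitute $\bR=\sqrt d\,\mathbf a$. Split the cutoff into $O(d^{2p})$ smooth bumps, each adapted to a ball of radius $A/(nd^2)$ whose center $\mathbf a^0$ satisfies $A\le|\mathbf a^0|\le4A$. For a given bump, relabel the vertices so that $|a^0_{12}|\ge A/n$. Use the entries other than $a_{13}$ as coordinates on $\mathcal H$, and put $q=(a_{12}-a^0_{12},\,a_{23}-a^0_{23})$. Freeze the remaining $p-2$ coordinates and the vertices $z=x_3,x_4,\dots,x_n$. The phase is then
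$$-a^0_{12}\,x_1\cdot x_2+q\cdot\Delta(x_1,x_2),$$
plus a function of $x_1$ and a function of $x_2$, both independent of $q$. Lemma \ref{high} yields
$$|J(2T)-J(T)|\le d^{C}L^2A^{p-2}A^{1-\sigma}\le d^{C+1}L^2\,T^{-d^{-c}}.$$
Put $T_1=(Ld)^{C_2d^c}$ with $C_2=C_2(n)$ large. Summing a geometric series, we find that $J(2^jT_1)=J(T_1)+o(1)$ uniformly in $j\ge0$.

We have $\log T_1\lesssim d^c\log d$ in Case 1 and $\log T_1\lesssim d^{3c}$ in Case 2. In both cases $2T_1\le\exp(d^{4c})$ and $\alpha T_1^p=o(1)$. So by \eqref{middle}, for every fixed $T\ge1$,
\begin{equation}\label{step2}
\sup_{j\ge0}\Big|J(2^jT_1)-\int_{|\bR|\le T}\Phi(\bR)\,d\bR\Big|\lesssim e^{-T/(2n)}+o(1).
\end{equation}

\subsection{Proof of STEP 3}
Let $\mathcal K$ be the set of probability measures $\rho$ on $\R$ with $|\widehat\rho(R)|\le e^{R_0-|R|}$ for all $R$. Each $\rho\in\mathcal K$ has a real analytic density $\rho(t)$, which is therefore positive almost everywhere. So for any $\rho_{ij}\in\mathcal K$, Fourier inversion gives
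$$\int_{\mathcal H}\prod_{i<j}\widehat\rho_{ij}(R_{ij})\,d\bR=c_n\int_\R\prod_{i<j}\rho_{ij}(t)\,dt>0 .$$
The left side is weakly continuous, by dominated convergence. The measures in $\mathcal K$ with second moment at most $2C_1$ form a weakly compact set. For such measures the integral is therefore at least some $c_0=c_0(n)>0$.

Fix $T\ge1$ and $0<\varepsilon<1$. We claim that there are partitions $\mathcal P_i$ of $F_i$, with a number of cells bounded in terms of $n,T,\varepsilon$, such that
\begin{equation}\label{weak}
\Big|\E\Big[\Big(e^{iRD_{jk}}-\E\big(e^{iRD_{jk}}\,\big|\,\mathcal P_j\times\mathcal P_k\big)\Big)f(x_j)g(x_k)\Big]\Big|\lesssim\varepsilon
\end{equation}
for all $j<k$, $|R|\le T$ and $|f|,|g|\le1$. By \eqref{tight} it suffices to treat $R\in\varepsilon\mathbb Z$, and we may take $f,g$ to be indicator functions. Start from the trivial partitions. Whenever the left side exceeds $\varepsilon$, refine $\mathcal P_j,\mathcal P_k$ by the two sets involved. The sum over $j,k,R$ of the squared $L^2$ norms of the conditional expectations then grows by at least $\varepsilon^2$. This sum is $O(T/\varepsilon)$, so the process stops after boundedly many steps.

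For a choice of cells $\mathbf X=(X_1,\dots,X_n)$, let $w_{\mathbf X}$ be its probability, and let $\rho_{\mathbf X,ij}$ be the law of $D_{ij}$ given $x_i\in X_i$ and $x_j\in X_j$. Applying \eqref{weak} to one edge at a time, we get
\begin{equation}\label{count}
\Phi(\bR)=\sum_{\mathbf X}w_{\mathbf X}\prod_{i<j}\widehat\rho_{\mathbf X,ij}(R_{ij})+O(\varepsilon),\qquad|\bR|\le T.
\end{equation}

Now suppose that the theorem fails for infinitely many $d$. Pass to a subsequence along which the numbers of cells are constant and each $w_{\mathbf X}$ converges, and discard those $\mathbf X$ whose weight tends to zero. By \eqref{tight} the remaining $\rho_{\mathbf X,ij}$ are tight, so we may assume that they converge weakly. By \eqref{hered}, and since $\alpha\to0$, the limits lie in $\mathcal K$. By \eqref{tight} and Markov's inequality, those $\mathbf X$ for which all the limits have second moment at most $2C_1$ have total limiting weight at least $\frac12$. Integrating \eqref{count} and using \eqref{step2}, we obtain along this subsequence
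$$\liminf_{d\to\infty}\ \inf_{j\ge0}\ \operatorname{Re}J(2^jT_1)\ge\frac{c_0}2-Ce^{-T/(2n)}-C\varepsilon T^p.$$
The constants $c_0$ and $C$ do not depend on $T$ or $\varepsilon$. Choosing $T$ large and then $\varepsilon$ small contradicts \eqref{Jzero}. This proves Theorem \ref{main}. \qed

\section{Proof of Lemma \ref{pieces}}

Let $\ell=\log N$, $\theta=\ell^{-3}$ and $s'=s-d/\ell$. For $\tau>0$, $A\succ0$ and $v,w\in\R^d$, consider
$$\mathcal J=\tau^{s'/2}(\det A)^{\theta/2}e^{-\tr A/(2N)}\int_Xe^{-\tau|x-v|^2/2-A[x-w]/2}\,d\mu(x).$$
By \eqref{norm} the integral is at most $\min(\tau^{-s/2},\mu(X))$. The factor $(\det A)^{\theta/2}e^{-\tr A/(2N)}$ is at most $(\theta N)^{\theta d/2}$, and it tends to zero outside compact sets of positive definite matrices. As $X$ is bounded, $\mathcal J$ attains its maximum, at $(\tau,v,A,w)$ say. Let $\lambda$ be the probability measure on $X$ proportional to $e^{-\tau|x-v|^2/2-A[x-w]/2}d\mu$. In the notation of Definition \ref{defreg}, the first order conditions are
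$$v=w=\bar x,\qquad\tr\Sigma=s'/\tau,\qquad\theta A^{-1}=\Sigma+I/N=S.$$
Let $x\sim\lambda$ and $y=x-\bar x$. Comparing with other values of $(\tau,v)$ gives
\begin{equation}\label{var1}
\E\,e^{\tau|y|^2/2-\tau'|y-v'|^2/2}\le(\tau/\tau')^{s'/2},\qquad\tau'>0,\ v'\in\R^d.
\end{equation}

\emph{Property (a).} At $(1,0,\theta I,0)$ we have $\mathcal J\ge\theta^{\theta d/2}e^{-\theta d-\sqrt d}$. Comparison with the upper bounds above gives
$$\tau^{d/(2\ell)}\le N^{\theta d/2}e^{\theta d+\sqrt d},\qquad\text{so}\qquad\log\tau\le3/\ell+2d^{-1/4}.$$
Also $|\bar x|^2+s'/\tau=\E|x|^2\le s+1$. When $N_0$ and $d$ are large, both $s'/d$ and $(s+1)/d$ are close to $\frac12$. It follows that $\tau$ is close to $1$, $|\bar x|^2/d$ is close to $0$, and $\tr\Sigma/d$ is close to $\frac12$. Finally, \eqref{var1} with $\tau'=\tau$ says that $\E e^{\xi\cdot y}\le e^{|\xi|^2/(2\tau)}$ for all $\xi$, so $\Sigma\preceq I/\tau$.

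\emph{Property (b).} Taking $\tau'=\tau+t$ in \eqref{var1} and completing the square, we get for all $\xi$
$$\E\,e^{-t|y-\xi|^2/2}\le(t'/t)^{s'/2}e^{-t'|\xi|^2/2},\qquad\frac1{t'}=\frac1t+\frac1\tau.$$
Iterating $m$ times gives $Q_{\lambda^{*m}}(t)\le(1+mt/\tau)^{-s'/2}$, which implies (b).

\emph{Property (c).} Let $u=S^{-1/2}y$, so that $A[y]=\theta|u|^2$, and let $\|H\|\le\theta/4$. In $\mathcal J$ replace $A$ by $S^{-1/2}(\theta I-2H)S^{-1/2}$ and let $w$ be arbitrary. Maximality gives, for all $\xi$,
\begin{align*}
\log\E e^{\xi\cdot u+H[u]}&\le-\frac\theta2\log\det\Big(I-\frac{2H}\theta\Big)-\frac{\tr(S^{-1}H)}N+\frac12(\theta I-2H)^{-1}[\xi]\\
&\le\tr\big((I-S^{-1}/N)H\big)+\frac{2\|H\|_2^2+|\xi|^2}\theta .
\end{align*}
The covariance matrix of $u$ is $I-S^{-1}/N$, so (c) follows. \qed

\section{Proof of Lemma \ref{bilinear}}

If $u_1,u_2,\dots$ are independent $\kappa$-concentrated vectors in $\R^r$ and $c_i$ are real numbers, then
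\begin{equation}\label{tail}
\Pp\Big(\big|\textstyle\sum c_iu_i\big|^2>16\kappa r\sum c_i^2\Big)\le e^{-r}.
\end{equation}
Indeed, if $\sum c_i^2=1$, then $U=\sum c_iu_i$ satisfies $\E e^{v\cdot U}\le e^{\kappa|v|^2}$, and averaging over $v=G/(2\sqrt\kappa)$ gives $\E e^{|U|^2/(8\kappa)}\le2^{r/2}$.

The key fact is that sums of concentrated vectors spread at nearly the Gaussian rate, even with fewer summands than dimensions. It is proved in the next section.

\begin{lemma}\label{smallball}
There is an absolute constant $\kappa_0$ such that the following holds. Let $\kappa_0\le\kappa\le r^{1/100}$, and let $j_0,j_1$ be integers with $r^{0.99}\le j_0\le j_1\le r$. Let $u_1,\dots,u_{j_1}$ be independent copies of a $\kappa$-concentrated vector in $\R^r$ with identity covariance, and put $U_j=u_1+\dots+u_j$. Then there is an event $\mathcal G_0$, determined by these vectors, such that $\Pp(\mathcal G_0^c)\le e^{-r/\kappa^7}$ and
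$$\sup_{Z\in\R^r}\Pp\big(\mathcal G_0,\ |U_{j_1}-Z|^2\le j_0r/\kappa\big)\le C^r(j_0/j_1)^{0.498r}.$$
\end{lemma}

\subsection*{An uncertainty inequality}
Let $a>0$ and $B\succeq I$. Let $\varrho$ and $\lambda'$ be positive measures of mass at most $1$, carried by $\{B^{-1}[aw]\le d\}$ and $\{|y|^2\le d\}$ respectively. If $\omega$ is a complex measure with $|\omega|\le\varrho$, then
\begin{equation}\label{unc}
\int|\widehat\omega(ay)|^2d\lambda'(y)\le C^d\,Q_\varrho(a^2)\,(\det B)^{1/2}Q_{\lambda'}(B).
\end{equation}
By scaling we may take $a=1$. Put $d\omega'=e^{B^{-1}[w]/2}d\omega$, so that $|\omega'|\le e^{d/2}\varrho$ and $\widehat\omega(y)=\E\,\widehat{\omega'}(y+B^{-1/2}G)$. The left side of \eqref{unc} is thus at most
$$(\det B)^{1/2}\int|\widehat{\omega'}(\xi)|^2\int e^{-B[\xi-y]/2}d\lambda'(y)\,d\xi.$$
Since $B[\xi-y]/2\ge B[\xi-y]/4+|\xi|^2/8-d/4$, the inner integral is at most $e^{d/4-|\xi|^2/8}Q_{\lambda'}(B/2)$. As in \eqref{Qmon}, $Q_{\lambda'}(B/2)\le2^{d/2}Q_{\lambda'}(B)$. Now \eqref{unc} follows from
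$$\int|\widehat{\omega'}(\xi)|^2e^{-|\xi|^2/8}d\xi=(8\pi)^{d/2}\iint e^{-2|w-w'|^2}d\omega'(w)\,d\overline{\omega'}(w')\le C^dQ_\varrho(1).$$

\subsection*{Parameters}
Put
$$a=\frac R{\sqrt d},\quad k=\min(R^{3/2},d^{1/200}),\quad m=\Big\lceil\frac dk\Big\rceil,\quad N=a^2m,\quad M=k^{1/6},\quad\kappa=16\ell^3,$$
where $\ell=\log N$. Then $\eta=\exp(-k^{2/3})$ and $M^2\le N\le R^2$. In particular, $N$ lies in the required range. As $\ell\le2\log R$, by taking $R_0$ large and $c$ small we can ensure that
\begin{equation}\label{small}
\text{$\ell$ is large, and $M$ exceeds any prescribed absolute power of $\ell$.}
\end{equation}
Write $X\lessapprox Y$ if $X\le\ell^{Cd}Y$. By property (b) and \eqref{Qmon}, for $i=1,2$,
\begin{equation}\label{frost}
Q_{\lambda_i^{*m}}(a^2)\lessapprox N^{-d/4},\qquad(\det B)^{1/2}Q_{\lambda_i}(B)\lessapprox t^{d/4}\quad(0\prec B\preceq tI,\ 1\le t\le N^3).
\end{equation}
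Let $\bar x_i$ be the mean of $\lambda_i$, let $S_i=\Sigma_i+I/N$, and let $r_i$ be the number of eigenvalues of $\Sigma_i$ that are at least $1/N$. Assume, for a contradiction, that $|\mathcal B_R(f\lambda_1,g\lambda_2)|>\eta$.

\subsection*{Passing to sums}
Let $\bar x_1+y_1,\bar x_1+y_2,\dots$ be independent with law $\lambda_1$, and put $W_j=y_1+\dots+y_j$. Suppose we are given
\begin{itemize}
\item an integer $j$ with $m\le j\le2mM$;
\item an event $\mathcal G$ with $\Pp(\mathcal G^c)\le e^{-d/\kappa^8}$, on which $S_1^{-1}[W_j]\le16\kappa jd$;
\item a restriction $\lambda'$ of $\lambda_2$ of mass at least $1-e^{-d}$.
\end{itemize}
Let $\varrho(\cdot)=\Pp(\mathcal G,\ W_j\in\cdot\,)$ and $B=16\kappa a^2jS_1$. Note that $B\succeq NS_1\succeq I$. We claim that
\begin{equation}\label{amp}
1\lessapprox Q_\varrho(a^2)\,(\det B)^{1/2}Q_{\lambda'}(B).
\end{equation}
Define $\omega(X)=\E\big[\one_{\mathcal G}\one_X(W_j)\prod_{i\le j}f(\bar x_1+y_i)\big]$. Then $|\omega|\le\varrho$ and $|\widehat\omega|\ge|\widehat{f\lambda_1}|^j-\Pp(\mathcal G^c)$. By assumption $\int|\widehat{f\lambda_1}(ay)|\,d\lambda_2(y)>\eta$. So Jensen's inequality and \eqref{small} give
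$$\int|\widehat\omega(ay)|\,d\lambda'(y)\ge\eta^j-2e^{-d/\kappa^8}\ge e^{-4d/M}-2e^{-8d/M}\ge e^{-d}.$$
Now \eqref{amp} follows from the Cauchy--Schwarz inequality and \eqref{unc}. We apply it twice.

\subsection*{Both measures are flat}
We show first that $r_1\le0.505d$. Suppose that $r=r_1>0.505d$. Let $P$ be the orthogonal projection onto the span of the eigenvectors of $\Sigma_1$ with eigenvalue at least $1/N$, and put $u_i=\Sigma_1^{-1/2}Py_i$. This vector has identity covariance on $\R^r$. It is the image of $S_1^{-1/2}y_i$ under a linear map of norm at most $\sqrt2$, so by (c) it is $\kappa$-concentrated. By \eqref{small}, Lemma \ref{smallball} applies with $j_0=\lceil160\kappa^2m\rceil$ and $j_1=\lfloor mM\rfloor$. Put $j=j_1+m$, $W'=W_j-W_{j_1}$ and
$$\mathcal G=\mathcal G_0\cap\{S_1^{-1}[W']\le16\kappa md\}\cap\{S_1^{-1}[W_j]\le16\kappa jd\}.$$
By \eqref{tail}, $\Pp(\mathcal G^c)\le e^{-d/\kappa^8}$.

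Fix $Z\in\R^d$. If $\mathcal G$ holds and $a^2|W_j-Z|^2\le4\ell d$, then $S_1^{-1}[W_j-Z]\le4\ell md$, because $S_1^{-1}\preceq NI$. It follows that $S_1^{-1}[W_{j_1}-Z]\le40\kappa md$, and hence
$$|U_{j_1}-\Sigma_1^{-1/2}PZ|^2\le80\kappa md\le j_0r/\kappa.$$
Since $W'$ is independent of $\mathcal G_0$ and $W_{j_1}$, we obtain
$$Q_\varrho(a^2)\le N^{-2d}+C^r(j_0/j_1)^{0.498r}\,Q_{\lambda_1^{*m}}(a^2)\lessapprox M^{-0.251d}N^{-d/4}.$$
Take $\lambda'=\lambda_2$. As $B\preceq64\kappa NM\,I$, \eqref{frost} gives $(\det B)^{1/2}Q_{\lambda_2}(B)\lessapprox(NM)^{d/4}$. So \eqref{amp} reads $1\lessapprox M^{-0.001d}$, contrary to \eqref{small}.

Thus $r_1\le0.505d$, and by symmetry $r_2\le0.505d$. In particular,
\begin{equation}\label{flat}
\det(NS_i)\le2^dN^{0.505d},\qquad i=1,2.
\end{equation}

\subsection*{Flat measures that are not orthogonal}
Now take $j=m$ and $\mathcal G=\{S_1^{-1}[W_m]\le16\kappa md\}$, so that $B=16\kappa NS_1$. Let $\lambda'$ be the restriction of $\lambda_2$ to $\{S_2^{-1}[y-\bar x_2]\le16\kappa d\}$. These choices are allowed by \eqref{tail}, and $Q_\varrho(a^2)\lessapprox N^{-d/4}$ by \eqref{frost}.

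On the support of $\lambda'$ we have $1\le e^{8d}\exp(-S_2^{-1}[y-\bar x_2]/(2\kappa))$. A product of two Gaussians, with arbitrary centers, is bounded by a translate of the Gaussian whose matrix is the sum of their matrices. Hence, with $B'=(NS_1+S_2^{-1})/\kappa\preceq NI$, \eqref{frost} gives
$$Q_{\lambda'}(B)\le e^{8d}Q_{\lambda_2}(B')\lessapprox N^{d/4}\det(NS_1+S_2^{-1})^{-1/2}.$$
By \eqref{amp} and \eqref{flat},
$$1\lessapprox\frac{\det(NS_1)\det S_2}{\det(I+NS_1S_2)}\lessapprox\frac{N^{0.01d}}{\det(I+NS_1S_2)}.$$
The eigenvalues of $S_1S_2$ lie in $[0,2]$, and their sum is at least $\tr(\Sigma_1\Sigma_2)\ge d/25$. By convexity $1+Nt\ge N^{t/2}$ on $[0,2]$, so $\det(I+NS_1S_2)\ge N^{0.02d}$. We arrive at $1\lessapprox N^{-0.01d}$, contrary to \eqref{small}. \qed

\section{Proof of Lemma \ref{smallball}}

Let $\delta=10^{-3}$, let $u$ be a copy of $u_1$, and put $\Lambda(v)=\log\E e^{v\cdot u}$. Then $\Lambda$ is convex and $0\le\Lambda(v)\le\kappa|v|^2$. Sums over $j$ run over $j_0<j\le j_1$, and we put $\Theta=\sum1/j$. Let $\mathcal G_0$ be the event that
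\begin{gather}
|u_i|^2\le16\kappa r,\quad|U_i|^2\le16\kappa ir\quad(i\le j_1),\qquad\Big|\sum u_j/j\Big|^2\le16\kappa r/j_0,\label{G1}\\
\sum U_j\cdot u_j/j\ge(1-\delta)r\Theta-r,\label{G2}\\
\Lambda(U_j/j)\le(1+\delta)\frac r{2j}\qquad(j_0<j\le j_1).\label{G3}
\end{gather}

\subsection*{The small ball bound}
Fix $Z$ and put $\zeta=Z-U_{j_1}$. The vector
$$v_j=(1-\delta)\frac{U_j+\zeta}j=(1-\delta)\frac{Z-u_{j+1}-\dots-u_{j_1}}j$$
depends only on the $u_i$ with $i>j$. Integrating out $u_{j_0+1},u_{j_0+2},\dots$ in turn, we see that
$$\mathcal L=\exp\sum\big(v_j\cdot u_j-\Lambda(v_j)\big)$$
has expectation $1$. Suppose that $\mathcal G_0$ holds and $|\zeta|^2\le j_0r/\kappa$. By \eqref{G1}, $|\zeta\cdot\sum u_j/j|\le4r$. By convexity,
$$\sum\Lambda(v_j)\le(1-\delta)\sum\Lambda(U_j/j)+\sum\frac{\kappa|\zeta|^2}{\delta j^2}\le(1-\delta)\sum\Lambda(U_j/j)+\frac r\delta.$$
So \eqref{G2} and \eqref{G3} give
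$$\log\mathcal L\ge\tfrac12(1-\delta)(1-3\delta)r\Theta-Cr\ge0.498\,r\log(j_1/j_0)-Cr.$$
Markov's inequality yields the stated bound.

\subsection*{The probability of $\mathcal G_0$}
By \eqref{tail}, \eqref{G1} fails with probability at most $(2r+1)e^{-r}$. For the other conditions we use the following consequence of \eqref{HW}. Let $\beta,t>0$, and let $b_i,H_i$ depend only on $u_1,\dots,u_{i-1}$, with $\beta\|H_i\|\le1/\kappa$. Then, outside an event of probability $e^{-t}$,
\begin{equation}\label{mart}
\sum_i\big(b_i\cdot u_i+H_i[u_i]-\tr H_i\big)\le\kappa\beta\sum_i\big(|b_i|^2+\|H_i\|_2^2\big)+\frac t\beta.
\end{equation}
This is Markov's inequality for the exponential supermartingale obtained by applying \eqref{HW} to $(\beta b_i,\beta H_i)$.

For \eqref{G2}, take $b_j=-U_{j-1}/j$, $H_j=-I/j$, $\beta=\kappa^{-3}$ and $t=r\kappa^{-3}$. Under \eqref{G1} we have $|b_j|^2+\|H_j\|_2^2\le17\kappa r/j$, so \eqref{mart} gives
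$$\sum(r-U_j\cdot u_j)/j\le17r\Theta/\kappa+r.$$
This implies \eqref{G2} if $\kappa_0$ is large.

For \eqref{G3}, fix $j$ and put $K=17\kappa^3r/j\le17r^{0.04}$. Let $|v|^2\le16\kappa r/j$. Write $\E_v$ for expectation with the weight $e^{v\cdot u-\Lambda(v)}$, and put $\Gamma(v)=\E_v\,uu^T$. We need three bounds. First, convexity and $0\le\Lambda\le\kappa|\cdot|^2$ give $|\nabla\Lambda(v)|\le4\kappa|v|$. Second, if $\|H\|_2=1/\kappa$, then Jensen's inequality and \eqref{HW} give
$$\tr(H\Gamma(v))\le\log\E_ve^{H[u]}\le\tr H+\kappa|v|^2+1,$$
and therefore $\|\Gamma(v)-I\|_2\le K$. Third, for a unit vector $w$ we have $\E_ve^{\pm w\cdot u}\le e^{\kappa(|v|+1)^2}\le e^K$, so $\E_ve^{|w\cdot u|/K}\le2e$ by Jensen's inequality. By the third bound and Taylor's formula, for $|h|\le1/(2K)$,
$$\Lambda(v+h)-\Lambda(v)=\log\E_ve^{h\cdot u}\le\nabla\Lambda(v)\cdot h+\tfrac12\Gamma(v)[h]+CK^3|h|^3.$$

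Under \eqref{G1} we may apply this with $v=U_{i-1}/j$ and $h=u_i/j$ for each $i\le j$, since $K|h|\le68r^{-0.445}$. Summing over $i$, we get
$$\Lambda(U_j/j)\le\sum_{i\le j}\big(b_i\cdot u_i+H_i[u_i]\big)+Cr^{-1/3},\qquad b_i=\frac{\nabla\Lambda(U_{i-1}/j)}j,\quad H_i=\frac{\Gamma(U_{i-1}/j)}{2j^2}.$$
Redefine $b_i$ and $H_i$ to be zero when $|U_{i-1}|^2>16\kappa jr$, which changes nothing under \eqref{G1}. Then we always have
$$|b_i|^2\le\frac{256\kappa^3r}{j^3},\qquad\|H_i\|_2^2\le\frac r{j^4},\qquad\tr H_i\le\frac{r+K\sqrt r}{2j^2}.$$
Apply \eqref{mart} with $\beta=j\kappa^{-5}$ and $t=r\kappa^{-6}$. Outside an event of probability $e^{-r/\kappa^6}$, \eqref{G1} implies
$$\Lambda(U_j/j)\le\frac{r+K\sqrt r}{2j}+\frac{258r}{\kappa j}+Cr^{-1/3}\le(1+\delta)\frac r{2j},$$
provided that $\kappa_0$, and hence $r$, is large. Altogether,
$$\Pp(\mathcal G_0^c)\le(2r+1)e^{-r}+(r+1)e^{-r/\kappa^6}\le e^{-r/\kappa^7}.$$
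This proves the lemma. \qed

\section{Proof of Lemma \ref{high}}\label{sechigh}

By conjugation we may assume $a>0$. Let $\mathcal F_a(\xi,\eta)=(a/2\pi)^{d/2}e^{-ia\xi\cdot\eta}$, the kernel of a unitary operator on $L^2(\R^d)$.

\subsection*{An exact factorization}
Put $\tau=1+a^2$, $w=a^2+a\sqrt\tau$ and $b=\sqrt{w^2+a^2}$, so that $b^2=2aw\sqrt\tau$. Define
$$\psi(x,\xi)=\Big(\frac{b^2}{2\pi a}\Big)^{d/4}e^{\,bx\cdot\xi-w(|x|^2+|\xi|^2)/2},\qquad\Psi f(\xi)=\int\psi(x,\xi)f(x)\,d\nu_0(x).$$
A Gaussian integration gives
$$\int\psi(x,\xi)\psi(x',\xi)\,d\xi=\tau^{d/4}\exp\Big(\frac{|x'|^2}2-\frac\tau2\Big|x'-\frac{ax}{\sqrt\tau}\Big|^2\Big).$$
So by \eqref{norm}, for every $|f|\le1$,
\begin{equation}\label{Psi}
\|\Psi f\|_{L^2}^2\le\tau^{d/4-s/2}\le a^{-\sigma}.
\end{equation}
Write $X=(x,y)$ and $\Xi=(\xi,\eta)$, and let $\Gamma=\left(\begin{smallmatrix}w&ia\\ia&w\end{smallmatrix}\right)\otimes I_d$. Completing the square shows that
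$$\psi(x,\xi)\mathcal F_a(\xi,\eta)\psi(y,\eta)=e^{-iax\cdot y}\Big(\frac b{2\pi}\Big)^de^{-\Gamma[\Xi-\Xi_0]/2},\qquad\Xi_0=\frac{(wx-iay,\ wy-iax)}b.$$
The function $\Theta=q\cdot\Delta$ is a quadratic polynomial on $\R^{2d}$. Let $H$ be its Hessian. Multiplying by $e^{i\Theta(\Xi)}$ and integrating, we get
\begin{equation}\label{factor}
\iint\psi(x,\xi)\mathcal F_a(\xi,\eta)e^{iq\cdot\Delta(\xi,\eta)}\psi(y,\eta)\,d\xi\,d\eta=e^{-iax\cdot y+iq\cdot\Delta(x,y)}\,e^{P_q(x,y)},
\end{equation}
where
$$P_q=i\big(\Theta(\Xi_0)-\Theta(X)\big)-\tfrac12(\Gamma-iH)^{-1}[\nabla\Theta(\Xi_0)]-\tfrac12\log\det(I-i\Gamma^{-1}H).$$
All matrices here are $2\times2$ matrices tensored with $I_d$. Allow $q$ to be complex, with $|q_1|,|q_2|\le2h$. Then $\|H\|\lesssim h$ and $\|\Gamma^{-1}\|\lesssim a^{-2}$, and the map $X\mapsto\Xi_0$ differs from the identity by $O(1/a)$. So $P_q$ is a linear combination of $1$ and the six inner products among $x,y,z$, with coefficients that are holomorphic in $q$ and of size $O(h/a)=O(d^{-2})$.

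On $\Omega$ every inner product is at most $d$ in modulus, and $x\cdot y=\sum x_iy_i$ is a sum of $d$ products with $|x_i|,|y_i|\le\sqrt d$. Expanding the exponential therefore gives
$$e^{-P_q(x,y)}=\sum_lc_l(q)f_l(x)g_l(y)\quad(x,y\in\Omega),\qquad|f_l|,|g_l|\le1,\qquad\sum_l\sup|c_l|\lesssim1,$$
with $c_l$ holomorphic on the polydisc. By Cauchy's estimates, $c_l\phi$ satisfies the hypotheses on $\phi$, up to a factor $O(\sup|c_l|)$. In view of \eqref{factor}, it suffices to prove, for $\phi,f,g$ as in the lemma, that
\begin{equation}\label{goal}
\Big|\iint\Psi f(\xi)\,\mathcal T(\xi,\eta)\,\Psi g(\eta)\,d\xi\,d\eta\Big|\lesssim d^4a^{1-\sigma},\qquad\mathcal T=\mathcal F_a\int\phi(q)e^{iq\cdot\Delta}dq.
\end{equation}

\subsection*{The operator $\mathcal T$}
We may compute norms of $\mathcal T$ after translating $z$ to the origin, since this only multiplies $\mathcal F_a$ by unimodular functions of $\xi$ and of $\eta$. With $r=|\xi|$ and $t=|\eta|$,
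$$\mathcal T(\xi,\eta)=\int\tilde\phi(q)\,\mathcal F_{a+q_1}(\xi,\eta)\,e^{i(q_1t^2+q_2(t^2-r^2))/2}dq,\qquad\tilde\phi=\Big(\frac a{a+q_1}\Big)^{d/2}\phi.$$
As $h=a/d^2$, the function $\tilde\phi$ obeys the same bounds as $\phi$, up to a constant. In particular $\|\mathcal T\|_{L^2\to L^2}\lesssim h^2$.

Decompose $L^2(\R^d)$ into spherical harmonics. On each summand of degree $l$, identified with $L^2(0,\infty)$, the operator $\mathcal F_a$ has kernel $(-i)^la\sqrt{rt}\,J_\beta(art)$, where $\beta=l+\frac d2-1$ (\cite[Chapter IV]{SW}). Schl\"afli's formula (\cite[\S6.2]{W}) states that for $u>0$,
$$J_\beta(u)=\frac1{2\pi}\int_{-\pi}^\pi e^{i(u\sin\vartheta-\beta\vartheta)}d\vartheta-\frac{\sin\beta\pi}\pi\int_0^\infty e^{-u\sinh v-\beta v}dv.$$
The last term is at most $1/u$ in modulus. We integrate by parts three times in $q_2$ and, in the first term, twice in $q_1$. This bounds the kernel $k$ of $\mathcal T$ on each summand, uniformly in $\beta$:
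$$|k(r,t)|\lesssim\frac{ah\sqrt{rt}}{(1+h|t^2-r^2|)^3}\Big(\int_{-\pi}^\pi\frac{h\,d\vartheta}{(1+h|rt\sin\vartheta+t^2/2|)^2}+\frac1{rt}\Big).$$
If $t\le\frac32r$, the zeros of $\sin\vartheta+t/(2r)$ are uniformly non-degenerate, and the $\vartheta$-integral is $O(1/(rt))$. If $t>\frac32r$, then $t^2-r^2\gtrsim rt$, and the integral is at most $2\pi h\lesssim(1+h|t^2-r^2|)/(rt)$. In both cases
$$|k(r,t)|\lesssim\frac a{\sqrt{rt}}\cdot\frac h{(1+h|t^2-r^2|)^2}.$$
Let $\delta=d^{-2}/2$. By Schur's test, the restriction of $\mathcal T$ to $r,t\ge\delta$ has norm $O(a\delta^{-2})=O(d^4a)$. Together with \eqref{Psi}, this proves \eqref{goal} for the part of the integral where $|\xi-z|\ge\delta$ and $|\eta-z|\ge\delta$.

It remains to treat the ball $B(z,\delta)$, in the original coordinates. We have $b\ge2a^2$, $0\le b-w\le\frac14$, and
$$\psi(x,\xi)\le a^d\exp\Big(-\frac b2|x-\xi|^2+\frac{b-w}2\big(|x|^2+|\xi|^2\big)\Big).$$
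If $f(x)\ne0$ and $\xi\in B(z,\delta)$, then $|x-\xi|\ge\delta$. Since $a\ge d^3$, we have $a^2\delta^2\ge da^{1/3}/4$, and so $\psi(x,\xi)\le a^de^{d-a^2\delta^2}\le a^{-d}$. Thus $\Psi f$, and likewise $\Psi g$, has $L^2$ norm at most $a^{-d}$ on $B(z,\delta)$. The rest of the integral in \eqref{goal} is therefore $O(h^2a^{-d})=O(a^{1-\sigma})$. \qed

\begin{thebibliography}{99}

\bibitem{B86} J. Bourgain, \emph{A Szemer\'edi type theorem for sets of positive density in $\R^k$}, Israel J. Math. 54 (1986), 307--316.

\bibitem{B05} J. Bourgain, \emph{More on the sum-product phenomenon in prime fields and its applications}, Int. J. Number Theory 1 (2005), 1--32.

\bibitem{F92} K. J. Falconer, \emph{On a problem of Erd\H os on fractal combinatorial geometry}, J. Combin. Theory Ser. A 59 (1992), 142--148.

\bibitem{FK99} A. Frieze and R. Kannan, \emph{Quick approximation to matrices and applications}, Combinatorica 19 (1999), 175--220.

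\bibitem{HI08} D. Hart and A. Iosevich, \emph{Ubiquity of simplices in subsets of vector spaces over finite fields}, Anal. Math. 34 (2008), 29--38.

\bibitem{IL19} A. Iosevich and B. Liu, \emph{Equilateral triangles in subsets of $\R^d$ of large Hausdorff dimension}, Israel J. Math. 231 (2019); arXiv:1603.01907.

\bibitem{IM23} A. Iosevich and \'A. Magyar, \emph{Simplices in thin subsets of Euclidean spaces}, Anal. PDE 16 (2023); arXiv:2009.04902.

\bibitem{LMP} A. Lott, \'A. Magyar and N. R. Ponagandla, \emph{Power-saving density bounds for $K$-point configurations in $\mathbb Z^d$}, arXiv:2609.13126.

\bibitem{Ma10} P. Maga, \emph{Full dimensional sets without given patterns}, Real Anal. Exchange 36 (2010/11), 79--90.

\bibitem{M17} A. M\'ath\'e, \emph{Sets of large dimension not containing polynomial configurations}, Adv. Math. 316 (2017); arXiv:1201.0548.

\bibitem{OAI} OpenAI, \emph{The Falconer distance conjecture in all dimensions}, preprint (2026), github.com/openai/math.

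\bibitem{PR} E. A. Palsson and F. Romero Acosta, \emph{A Mattila--Sj\"olin theorem for simplices in low dimensions}, arXiv:2208.07198.

\bibitem{P17} H. Parshall, \emph{Simplices over finite fields}, Proc. Amer. Math. Soc. 145 (2017); arXiv:1606.04040.

\bibitem{RV13} M. Rudelson and R. Vershynin, \emph{Hanson--Wright inequality and sub-gaussian concentration}, Electron. Commun. Probab. 18 (2013); arXiv:1306.2872.

\bibitem{SW} E. M. Stein and G. Weiss, \emph{Introduction to Fourier Analysis on Euclidean Spaces}, Princeton University Press, 1971.

\bibitem{W} G. N. Watson, \emph{A Treatise on the Theory of Bessel Functions}, second edition, Cambridge University Press, 1944.

\end{thebibliography}

\end{document}
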